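\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Heat semigroups in complex time]{Sharp Comparison Theorems and Spectral Multipliers\\ for Heat Semigroups in Complex Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47D07, 58J35, 42B15, 47A60}
\keywords{Holomorphic semigroups, Ricci curvature, complex hypercontractivity, spectral multipliers, Hodge-Laguerre operator}

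\begin{abstract}
We prove that the Euclidean and the Gaussian heat flows are extremal in complex time among diffusions with the same curvature bound. Under nonnegative Ricci curvature, the $L^p$ norm of $e^{z\Delta}$ is at most its Euclidean value, for all $p$ and all $\Re z>0$. For $p\le q$ on the same side of $2$ we obtain the sharp $L^p$--$L^q$ bound in terms of the asymptotic volume ratio. For the same exponents we show that the complex hypercontractivity theorem of Weissler and Epperson holds, on a full period strip, for every diffusion with positive Bakry-\'Emery curvature. The estimates pass, with the same constants, to all dominated self-adjoint semigroups. As an application we prove a dimension-free multiplier theorem, valid in particular for the Hodge-Laguerre operator, which requires holomorphy only in a region containing no translate of the critical sector.
\end{abstract}

\maketitle
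\tableofcontents

\section{Introduction}
Let $(X,\mu)$ be a $\sigma$-finite measure space and let $P_t=e^{tL}$ be a symmetric diffusion semigroup on it. The basic example is a complete Riemannian manifold with
$$
\mathrm{d}\mu=e^{-V}\dd\mathrm{vol},\qquad L=\Delta-\nabla V\cdot\nabla .
$$
The spectral theorem defines $P_z$ on $L^2(\mu)$ for $\Re z\ge0$.

Since the monograph of E.~M.~Stein \cite{St}, the behaviour of $P_z$ on $L^p$ has been a central matter in the harmonic analysis of semigroups, because it governs the functional calculus of $L$. Set $\phi_p=\arcsin|1-2/p|$. The operator $P_z$ is always a contraction on $L^p$ when $|\arg z|\le\pi/2-\phi_p$ \cite{LP}. Correspondingly, A.~Carbonaro and O.~Dragi\v{c}evi\'c \cite{CD1}, improving on M.~Cowling \cite{Co}, proved a multiplier theorem for functions holomorphic in the critical sector $S_{\phi_p}=\{|\arg\lambda|<\phi_p\}$. Neither angle can be improved in general.

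Much more is known for two models. For the Ornstein-Uhlenbeck semigroup, where $X=\BR^n$ and $\mu$ is the standard Gauss measure, F.~Weissler \cite{We} and J.~Epperson \cite{Ep} proved that, for $1<p\le q<\infty$, $\|P_z\|_{p\to q}\le1$ if and only if $z$ belongs to
\begin{equation}\label{Epq}
\mathbf E_{p,q}=\big\{z:\ |p-2-(q-2)e^{-2z}|\le p-q\,|e^{-2z}|\big\}.
\end{equation}
For the Euclidean heat semigroup, $\|e^{z\Delta}\|_{p\to q}$ is computed by testing on complex Gaussians \cite{We,Ep,Li}; the value for $p=q$ is written out in \cite[Theorem 6.2]{CD2}. The proofs of these results, like that in \cite{Ja} and those of the discrete analogues (see \cite{HI}), rest on the product or Gaussian structure of the space. On an $n$-manifold with nonnegative Ricci curvature, Gaussian kernel bounds give
$$
\|e^{z\Delta}\|_{p\to p}\le C\,(|z|/\Re z)^{n|1/2-1/p|}
$$
with a constant depending on the dimension \cite{CCO,Bl}. The sharp comparison theorems of D.~Bakry and M.~\'Emery \cite{BE} and of Bakry, D.~Concordet and M.~Ledoux \cite{BCL} concern real time. We are not aware of any earlier sharp comparison theorem under a curvature bound in complex time.

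The starting point of this paper is the work of G.~Mauceri and M.~Spinelli \cite{MS} on the Hodge-Laguerre operator on $r$-forms on $\BR^d_+$. They showed that its heat semigroup is pointwise dominated by the Laguerre semigroup, a positively curved diffusion. They obtained dimension-free bounds for its Riesz transforms, and a multiplier theorem on a translate of $S_{\phi_p}$ with a constant depending on $\binom dr$. We ask what curvature and domination alone imply in complex time. So we let $T_z=e^{-z\BL}$ be \emph{any} self-adjoint semigroup, acting on functions or on sections of a Hermitian bundle, such that $|T_tf|\le P_t|f|$ for real $t>0$.

\medskip
Our first result, Theorem \ref{t:euclid}, says that if the curvature is nonnegative and the dimension is at most $N$, then
$$
\|T_z\|_{p\to p}\le\|e^{z\Delta}\|_{L^p(\BR^N)\to L^p(\BR^N)}\qquad\forall p\in[1,\infty],\quad\Re z>0 .
$$
For instance, the heat kernel of every complete $n$-manifold with $\mathrm{Ric}\ge0$ satisfies
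$$
\int_X|p_z(o,\cdot)|\dd\mathrm{vol}\le\Big(\frac{|z|}{\Re z}\Big)^{n/2},
$$
with equality in $\BR^n$. If the asymptotic volume ratio $\vartheta$ is positive, and $p\le q\le2$ or $2\le p\le q$, then $\|T_z\|_{p\to q}$ is at most $\vartheta^{1/q-1/p}$ times the Euclidean norm. These estimates seem to be new even for Schr\"odinger operators and Dirichlet Laplacians in $\BR^n$.

Our second result, Theorem \ref{t:gauss}, is the complex-time version of the Bakry-\'Emery theorem. If the curvature is at least $K>0$ and $\mu$ is a probability measure, then
$$
\|T_z\|_{p\to q}\le1\qquad\text{whenever}\quad Kz\in\mathbf E_{p,q},\quad K|\Im z|\le\pi/2,
$$
again for $p\le q$ on the same side of $2$. The strip is a full period of $\mathbf E_{p,q}$, and inside it the region is optimal. The theorem applies to all uniformly log-concave measures and to all manifolds with $\mathrm{Ric}\ge K$. In both results the restriction on the exponents cannot be dropped (Remark \ref{r:sharp}).

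As an application we prove, in Theorem \ref{t:mult}, that under positive curvature a multiplier of Mihlin type need only be holomorphic in a region which at infinity has the form
$$
|\Im\lambda|\le\tan\phi_p\,\Re\lambda-b\,(\Re\lambda)^{1/3},
$$
with $b$ arbitrarily large. For the Hodge-Laguerre operator the bound is independent of $d$, of $r$ and of the type parameter.

\medskip
All these results come from one family of two-weight $L^2$ inequalities. To prove it we join $0$ to $z$ by a \emph{curved} path $z(t)$ and differentiate
$$
\int|T_{z(t)}f|^2\exp\big(\kappa\,P_{s(t)}\log P_{\sigma(t)}h\big)\dd\mu .
$$
The time $s(t)$ vanishes at both ends of the path. In between, thanks to curvature, $P_{s(t)}$ smooths the logarithm of the weight, and this pays for moving in directions outside the sector of contractivity. Exponential weights in energy estimates are the basis of Davies' method \cite{Da} and of the integral maximum principle \cite{Gri}. The expression $P_s\log P_{t-s}h$ is familiar from proofs of logarithmic Harnack inequalities \cite{Wa}. The new point is to let the three times $z,s,\sigma$ move independently, along curves for which nothing is lost on Gaussians.

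Section \ref{s:diff} fixes the setting and recalls the real-time estimates. Section \ref{s:dom} introduces dominated semigroups and proves an energy inequality for them. In Section \ref{s:two} we state the Two-Weight Theorem and derive the comparison theorems from it. The weight is studied in Section \ref{s:weight}, and the Two-Weight Theorem is proved in Section \ref{s:proof}. Section \ref{s:mult} deals with multipliers.

\section{Diffusion operators on functions}\label{s:diff}
\subsection{The operator $L$}
We work in the framework of \cite[Section 2]{AGS}. Thus $\cE$ is a strongly local symmetric Dirichlet form on $L^2(X,\mu)$ with carr\'e du champ $\Gamma$, generator $L$ and semigroup $P_t$, and we assume that $P_t1=1$. On a manifold, $\Gamma(f)=|\nabla f|^2$. We use the curvature-dimension condition in its gradient form, in two cases. For $0<N<\infty$, the condition $BE(0,N)$ means that
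\begin{equation}\label{BE0N}
\Gamma(P_tf)+\frac{2t}N\,(LP_tf)^2\le P_t\Gamma(f)\qquad\forall f\in D(\cE),\quad t>0 .
\end{equation}
For $K>0$, the condition $BE(K,\infty)$ means that
\begin{equation}\label{BEK}
\Gamma(P_tf)\le e^{-2Kt}P_t\Gamma(f)\qquad\forall f\in D(\cE),\quad t>0 .
\end{equation}
In the second case we also require that $\mu(X)=1$ and that $P_tf\to\int f\dd\mu$ as $t\to\infty$.

A complete connected $n$-manifold satisfies $BE(0,n)$ if $V=0$ and $\mathrm{Ric}\ge0$. It satisfies $BE(K,\infty)$ if $\mathrm{Ric}+\mathrm{Hess}\,V\ge K$ and $\mu$ is normalised \cite{BL,BGL}. The gradient bounds also hold on the corresponding $RCD$ spaces \cite{AGS,EKS}. Replacing $L$ by $cL$, $c>0$, preserves $BE(0,N)$ and turns $BE(K,\infty)$ into $BE(cK,\infty)$. Either condition implies \cite[Corollary 2.3]{AGS}
\begin{equation}\label{revP}
2t\,\Gamma(P_tf)\le P_t(f^2)\qquad\forall f\in L^2(\mu).
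\end{equation}

Denote by $\sA$ the space of real functions $w=c+f$, where $c\in\BR$, $f\in D(L)$, and $f$, $Lf$, $\Gamma(f)$ are bounded. We put $Lw=Lf$ and $\Gamma(w)=\Gamma(f)$. The space $\sA$ is invariant under $P_t$. It is also invariant under composition with smooth functions $\varphi$, and
\begin{equation}\label{chain}
L\varphi(w)=\varphi'(w)Lw+\varphi''(w)\Gamma(w),\qquad\Gamma(\varphi(w))=\varphi'(w)^2\,\Gamma(w).
\end{equation}
If $w\in\sA$, then $(P_\varepsilon w-w)/\varepsilon$ is uniformly bounded and tends to $Lw$ in $L^2$ as $\varepsilon\to0$. Hence it also converges weak$^*$ in $L^\infty$.

\subsection{Estimates in real time}
Under $BE(K,\infty)$, the theorems of Bakry-\'Emery \cite{BE} and Gross \cite{Gr} give
\begin{equation}\label{nelson}
\|P_\tau\|_{a\to b}\le1\qquad\text{if}\quad1\le a\le b<\infty,\quad b-1\le e^{2K\tau}(a-1).
\end{equation}
The form \eqref{BEK} of the gradient bound is enough for this. Indeed, the Fisher information $I(h)=\int\Gamma(h)/h\dd\mu$ satisfies
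$$
I(P_th)=\cE(h,P_t\log P_th)\le I(h)^{1/2}\big(e^{-2Kt}I(P_th)\big)^{1/2},
$$
and integrating $I(P_th)\le e^{-2Kt}I(h)$ in $t$ gives the logarithmic Sobolev inequality.

For $\Re\zeta>0$ let $g_\zeta(\xi)=(4\pi\zeta)^{-1/2}e^{-\xi^2/4\zeta}$, $\xi\in\BR$. Its norm in $L^p(\BR)$ is
\begin{equation}\label{gnorm}
\|g_\zeta\|_p=(4\pi|\zeta|)^{-1/2}\Big(\frac{4\pi|\zeta|^2}{p\Re\zeta}\Big)^{1/2p}.
\end{equation}
For $p\le q$ and $\Re z>0$ define
$$
G_{p,q}(z)=\sup_{\Re\zeta>0}\frac{\|g_{\zeta+z}\|_q}{\|g_\zeta\|_p}.
$$
Then $G_{p,q}(z)^n$ is the norm of $e^{z\Delta}:L^p(\BR^n)\to L^q(\BR^n)$ in the range of exponents considered below \cite{Ep,Li}. We use only the evident fact that it is a lower bound for this norm.

When $p<q$ we shall need the inequality
\begin{equation}\label{LSI}
\int f^2\log f^2\dd\mu\le\frac N2\log\Big(\frac{2\,\vartheta^{-2/N}}{\pi eN}\,\cE(f,f)\Big)\qquad\forall f\in D(\cE),\quad\|f\|_2=1 .
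\end{equation}
By a theorem of Balogh, Krist\'aly and Tripaldi \cite[Theorem 1.1]{BKT}, it holds on every $RCD(0,N)$ space, $N>1$, whose asymptotic volume ratio
$\vartheta=\lim_{R\to\infty}\mu(B(o,R))/(\omega_NR^N)$
is positive. Here $\omega_N$ is the volume of the Euclidean unit ball. The next lemma follows the method of \cite{BCL}; we recall the computation.

\begin{lem}\label{l:real}
Assume \eqref{LSI}. If $1<a<b<\infty$ and $(1-1/a)/t_1=(1-1/b)/t_0>0$, then
$$
\|P_{t_0-t_1}\|_{a\to b}\le\vartheta^{1/b-1/a}\big(\|g_{t_0}\|_b/\|g_{t_1}\|_a\big)^N .
$$
\end{lem}
\begin{proof}
Replacing $\mu$ by $\mu/\vartheta$, we may assume that $\vartheta=1$. Let $c=(1-1/a)/t_1$ and define $k=k(t)$ on $[t_1,t_0]$ by $1-1/k=ct$. For $0\le f\in L^1\cap L^\infty$ put $u=P_{t-t_1}f$ and $F=u^{k/2}/\|u^{k/2}\|_2$. Gross's differentiation formula \cite{Gr} and \eqref{LSI} give
$$
\frac{\mathrm d}{\mathrm dt}\log\|u\|_k=c\Big(\int F^2\log F^2\dd\mu-\frac{4t}k\cE(F,F)\Big)\le\frac{cN}2\Big(\log\frac k{4\pi t}-2\Big),
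$$
where we have maximised over the value of $\cE(F,F)$. By \eqref{gnorm}, the right hand side is $N\frac{\mathrm d}{\mathrm dt}\log\|g_t\|_{k(t)}$. Integrate over $[t_1,t_0]$.
\end{proof}

\section{Dominated semigroups}\label{s:dom}
\subsection{Definition and examples}
Let $\sH$ be a finite-dimensional complex Hilbert space and let $Y\subseteq X$ be measurable. Functions on $Y$ are extended by zero to $X$, and inner products are linear in the first variable.

\begin{definition}
A nonnegative self-adjoint operator $\BL$ on $L^2(Y;\sH)$ is \emph{dominated} by $L$ if $|e^{-t\BL}f|\le P_t|f|$ for all $f$ and all $t>0$.
\end{definition}

From now on $\BL$ is such an operator and $T_z=e^{-z\BL}$. Norms from $L^p$ to $L^q$ are computed on $L^2\cap L^p$, so that $\|T_z\|_{p\to q}=\|T_{\bar z}\|_{q'\to p'}$.

The first example is $\BL=-L$. Others are Dirichlet Laplacians on open subsets and magnetic Schr\"odinger operators with nonnegative potentials. Hermitian bundles are measurably trivial, so the definition also covers Hodge Laplacians with nonnegative Weitzenb\"ock term \cite{HSU}.

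Finally, let $X=\BR^d_+$ and $\alpha\in[-1/2,\infty)^d$, let $\mu$ be the probability measure proportional to $\prod x_i^{\alpha_i}e^{-x_i}\dd x$, and let
$$
L=\sum_i\big(x_i\partial_i^2+(\alpha_i+1-x_i)\partial_i\big).
$$
Denote by $\delta$ the exterior differential built from the derivatives $\sqrt{x_i}\,\partial_i$, and by $\BL_\alpha=\delta\delta^*+\delta^*\delta$ the Hodge-Laguerre operator. By \cite[Section 3.4]{MS}, $\BL_\alpha$ has integer spectrum, commutes with $\delta$, and satisfies $|e^{-t\BL_\alpha}\omega|\le e^{-rt/2}P_t|\omega|$ on $r$-forms. Thus $\BL_\alpha-r/2$ is dominated by $L$. Since $\Gamma(f)=|\delta f|^2$, the case $r=1$ shows that $L$ satisfies $BE(1/2,\infty)$.

\subsection{An energy inequality}
The next result does not use curvature.

\begin{prop}\label{p:energy}
Let $w\in\sA$, $u\in D(\BL)$, $\Re\zeta>0$ and $\nu\in\BR$. Then
$$
-2\Re\big(\zeta\langle\BL u,e^wu\rangle\big)\le\int|u|^2e^w\Big(\nu\,Lw+\frac{|\zeta|^2+\nu^2}{2\Re\zeta}\,\Gamma(w)\Big)\dd\mu .
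$$
\end{prop}
\begin{proof}
By homogeneity in $(\zeta,\nu)$ we may assume that $\zeta=1+i\beta$. Put $F=e^{w/2}u$ and $c_\pm=(\nu\pm|\zeta|)/2$. We claim that, for every bounded real $w$ and every $\varepsilon>0$,
\begin{equation}\label{discrete}
\Re\big(\zeta\langle T_\varepsilon u,e^wu\rangle\big)\le\frac12\sum_\pm\int|F|^2\,e^{-c_\pm w}P_\varepsilon(e^{c_\pm w})\dd\mu .
\end{equation}
By uniform approximation it suffices to consider $w=\sum w_j\mathbf 1_{E_j}$, where $(E_j)$ is a finite partition of $X$. Set
$$
F_j=F\mathbf 1_{E_j},\quad D_{jk}=\frac{w_k-w_j}2,\quad t_{jk}=\langle T_\varepsilon F_j,F_k\rangle,\quad m_{jk}=\int|F_j|^2P_\varepsilon\mathbf 1_{E_k}\dd\mu .
$$
Since $t_{kj}=\overline{t_{jk}}$, the left hand side of \eqref{discrete} equals
$$
\sum_{j,k}\frac{\zeta e^{D_{jk}}+\bar\zeta e^{-D_{jk}}}2\,t_{jk}=\sum_{j,k}(\cosh D_{jk}+i\beta\sinh D_{jk})\,t_{jk}.
$$
As $|\zeta|\ge1$, we have
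$$
|\cosh D+i\beta\sinh D|^2=1+|\zeta|^2\sinh^2D\le\cosh^2(|\zeta|D).
$$
Domination and the Cauchy-Schwarz inequality give
$$
|t_{jk}|\le\int(P_\varepsilon|F_j|^2)^{1/2}(P_\varepsilon\mathbf 1_{E_j})^{1/2}|F_k|\dd\mu\le\sqrt{m_{jk}m_{kj}}\le\frac{e^{\nu D_{jk}}m_{jk}+e^{\nu D_{kj}}m_{kj}}2 .
$$
So the left hand side of \eqref{discrete} is at most $\sum_{j,k}\cosh(|\zeta|D_{jk})e^{\nu D_{jk}}m_{jk}$, which is the right hand side. This proves the claim.

At $\varepsilon=0$ both sides of \eqref{discrete} equal $\|F\|_2^2$. If $w\in\sA$ we may compare their derivatives at $\varepsilon=0$. By \eqref{chain}, $e^{-cw}Le^{cw}=cLw+c^2\Gamma(w)$. The result follows, because $c_++c_-=\nu$ and $c_+^2+c_-^2=(|\zeta|^2+\nu^2)/2$.
\end{proof}

\section{The Two-Weight Theorem and its applications}\label{s:two}
Write $\langle v\rangle=\sqrt{1+v^2}$ and, for $0\le\kappa\le1$ and $0\le\rho<1$, define
$$
\Lambda(\kappa,\rho)=\int_0^\infty\big(\kappa+\rho v-\langle v\rangle\big)_+\,\frac{\mathrm dv}v .
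$$
Then $\Lambda=0$ exactly when $\kappa^2+\rho^2\le1$. If $\kappa^2+\rho^2>1$ and $\kappa<1$, the equation $\kappa+\rho v=\langle v\rangle$ has two roots $0<v_1<v_0$. Since $\langle v\rangle-\operatorname{arsinh}(1/v)$ is a primitive of $\langle v\rangle/v$,
\begin{equation}\label{Lambda}
\Lambda(\kappa,\rho)=\kappa\log\frac{v_0}{v_1}+\operatorname{arsinh}\frac1{v_0}-\operatorname{arsinh}\frac1{v_1}.
\end{equation}
The same primitive gives $\Lambda(1,\rho)=-\log(1-\rho^2)$.

\begin{thm}[Two-Weight Theorem]\label{t:two}
Let $z=x+iy$ with $x>0$, and let $\tau>0$. The inequality
\begin{equation}\label{two}
\int|T_zf|^2\,h^\kappa\dd\mu\le C\int|f|^2\,(P_\tau h)^\kappa\dd\mu
\end{equation}
holds for all $f\in L^2(Y;\sH)$ and all measurable $h\ge0$ in each of the following cases:
\begin{itemize}
\item[(i)] $L$ satisfies $BE(0,N)$, $0<\kappa\le1$, $\rho=|1-\kappa z/\tau|<1$, and $C=e^{N\Lambda(\kappa,\rho)/2}$;
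\item[(ii)] $L$ satisfies $BE(K,\infty)$, $K|y|<\pi$, $C=1$, and
\begin{equation}\label{kappa}
\kappa=\frac{\sinh K\tau\,\sinh Kx}{\cosh K\tau\,\cosh Kx-\cos Ky}.
\end{equation}
\end{itemize}
\end{thm}

The proof is given in Section \ref{s:proof}. Note that case (i), with $\kappa=1$ and $\tau=|z|^2/x$, is the pointwise estimate
$$
|T_zf|^2\le(|z|/x)^N\,P_{|z|^2/x}|f|^2 .
$$

To pass to $L^p$ norms, let $2<p\le q<\infty$ and put
$$
\kappa_0=1-2/p,\qquad\kappa_1=1-2/q .
$$
The quantity $\|u\|_q^2$ is the supremum of $\int|u|^2h^\kappa\dd\mu$ over all $h\ge0$ with $\|h\|_{\kappa/\kappa_1}\le1$. So, if $\kappa\ge\kappa_1$, \eqref{two} and H\"older's inequality yield
\begin{equation}\label{transfer}
\|T_z\|_{p\to q}^2\le C\,\|P_\tau\|^\kappa_{\kappa/\kappa_1\to\kappa/\kappa_0}.
\end{equation}
It remains to choose $\kappa$ and $\tau$ so that nothing is lost in the model spaces.

\subsection{Comparison with Euclidean space}
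\begin{thm}\label{t:euclid}
Suppose that $L$ satisfies $BE(0,N)$ and that $\Re z>0$.
\begin{itemize}
\item[(i)] For every $p\in[1,\infty]$,
$$
\|T_z\|_{p\to p}\le G_{p,p}(z)^N=\exp\Big(\frac N4\,\Lambda\big(|1-2/p|,|\sin\arg z|\big)\Big).
$$
\item[(ii)] If \eqref{LSI} holds as well, and $1\le p\le q\le2$ or $2\le p\le q\le\infty$, then
$$
\|T_z\|_{p\to q}\le\vartheta^{1/q-1/p}\,G_{p,q}(z)^N .
$$
\end{itemize}
\end{thm}
\begin{proof}
In the first three steps we assume that $2<p\le q<\infty$. Put $\theta=\arg z$.

\emph{Step 1: an extremal Gaussian.} By \eqref{gnorm}, $(\|g_{\zeta+z}\|_q/\|g_\zeta\|_p)^4$ is a constant multiple of
$$
Q(\zeta)=\Big|\frac\zeta{\zeta+z}\Big|^{2\kappa_0}\Big(\frac{\Re\zeta}{\Re(\zeta+z)}\Big)^{1-\kappa_0}\Big(\frac{\Re(\zeta+z)}{|\zeta+z|^2}\Big)^{\kappa_1-\kappa_0},
$$
and the constant is $1$ if $p=q$. The function $Q$ is continuous on the closed right half-plane and vanishes on the imaginary axis. Its upper limit at infinity is $0$ if $p<q$, and $1$ if $p=q$.

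Suppose that $p=q$ and $\cos\theta\ge\kappa_0$. Choose $\kappa=\kappa_0$ and $\tau=\kappa|z|/\cos\theta$. Then $\rho=|\sin\theta|$ and $\Lambda=0$, so \eqref{transfer} gives $\|T_z\|_{p\to p}\le1$. This applies also on the real line, so $G_{p,p}(z)=1$ and (i) holds. We exclude this case in Steps 2 and 3.

If $p=q$ and $\cos\theta<\kappa_0$, we use the expansion
$$
Q(Re^{i\psi})=1-\frac{|z|}{R\cos\psi}\big(\cos\theta+\kappa_0\cos(\theta-2\psi)\big)+O(R^{-2}),\qquad R\to\infty .
$$
Since $\theta\ne0$, there is $\psi\in(-\pi/2,\pi/2)$ with $\cos(\theta-2\psi)=-1$. Hence $\sup Q>1$. So in all the remaining cases $Q$ attains its maximum at a point $\zeta_0$ with $\Re\zeta_0>0$.

\emph{Step 2: choice of $\kappa$ and $\tau$.} Put $\zeta_1=\zeta_0+z$, $p_0=p$, $p_1=q$ and, for $j=0,1$,
$$
c_j=(p_j-2)\Re(1/\zeta_j),\qquad d_j=p_j\Re\zeta_j=2\Re\zeta_j+c_j|\zeta_j|^2 .
$$
The equation $\partial_{\bar\zeta}\log Q(\zeta_0)=0$ says that the number
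$$
\frac{\kappa_j}{\bar\zeta_j}+\frac{1-\kappa_j}{2\Re\zeta_j}=\frac{1+c_j\zeta_j}{d_j}
$$
does not depend on $j$. Write it as $\frac12\lambda e^{i\gamma}$ with $\lambda>0$. Since $|1+c_j\zeta_j|^2=1+c_jd_j>1$, we have $\lambda d_j/2=e^{\beta_j}$ with $\beta_j>0$. Thus $c_jd_j=e^{2\beta_j}-1$ and $c_j\zeta_j=e^{\beta_j+i\gamma}-1$. In terms of $v_j=1/\sinh\beta_j$, this gives
\begin{equation}\label{param}
c_j=\frac\lambda{v_j},\qquad\lambda\zeta_j=e^{i\gamma}(1+\langle v_j\rangle)-v_j,\qquad\kappa_j=\frac{|c_j\zeta_j|^2}{c_jd_j}=\langle v_j\rangle-v_j\cos\gamma .
\end{equation}
The function $v\mapsto\langle v\rangle\cos\gamma-v$ is decreasing and $\Re\zeta_1>\Re\zeta_0$, so $v_1<v_0$.

Define $\kappa$ and $\rho$ by the two equations $\kappa+\rho v_j=\langle v_j\rangle$. The function $\langle v\rangle$ is strictly convex, with slope in $(0,1)$ for $v>0$. Hence $0<\rho<1$, $\kappa<1$ and $\kappa^2+\rho^2>1$. By \eqref{param},
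\begin{equation}\label{kk}
\kappa-\kappa_j=(\cos\gamma-\rho)\,v_j .
\end{equation}
In particular $(\cos\gamma-\rho)(v_0-v_1)=\kappa_1-\kappa_0\ge0$. So $\kappa\ge\kappa_1$, with equality exactly when $p=q$. Finally put
$$
t_j=\kappa/c_j=\kappa v_j/\lambda,\qquad\tau=t_0-t_1 .
$$
By \eqref{param}, $\lambda z=(v_0-v_1)(1-\rho e^{i\gamma})$, that is, $1-\kappa z/\tau=\rho e^{i\gamma}$. Therefore \eqref{transfer} holds with $C=e^{N\Lambda(\kappa,\rho)/2}$.

\emph{Step 3: identification of the constant.} The function $g_{t_j}^\kappa$ is proportional to $|g_{\zeta_j}|^{p_j-2}$. So H\"older's inequality is an equality for this pair:
$$
\|g_{\zeta_j}\|_{p_j}^2\,\|g_{t_j}\|_{\kappa/\kappa_j}^\kappa=\int_\BR|g_{\zeta_j}|^2g_{t_j}^\kappa\dd\xi=(4\pi d_j)^{-1/2}(4\pi t_j)^{-\kappa/2}.
$$
Divide the identity for $j=1$ by that for $j=0$. Since $d_0/d_1=e^{\beta_0-\beta_1}$ and $t_0/t_1=v_0/v_1$, formula \eqref{Lambda} gives
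\begin{equation}\label{Gid}
G_{p,q}(z)^2=e^{\Lambda(\kappa,\rho)/2}\big(\|g_{t_0}\|_{\kappa/\kappa_0}/\|g_{t_1}\|_{\kappa/\kappa_1}\big)^\kappa .
\end{equation}

If $p=q$, then $\kappa=\kappa_0$, the last factor is $1$, and $\|P_\tau\|_{1\to1}\le1$. Moreover $\rho=\cos\gamma$ and $\theta=\arg(1-\rho e^{i\gamma})$, whence $\rho=|\sin\theta|$. So (i) follows from \eqref{transfer} and \eqref{Gid}.

If $p<q$, then \eqref{kk} shows that $(1-\kappa_j/\kappa)/t_j$ is positive and independent of $j$. So Lemma \ref{l:real} applies with $a=\kappa/\kappa_1$ and $b=\kappa/\kappa_0$. Together with \eqref{transfer} and \eqref{Gid} it gives
$$
\|T_z\|_{p\to q}^2\le\vartheta^{\kappa_0-\kappa_1}G_{p,q}(z)^{2N},
$$
which is (ii).

\emph{Step 4: the other exponents.} By \eqref{gnorm}, $\log G_{p,q}(z)$ is a continuous function of $(1/p,1/q)$ plus a supremum of affine functions. It is finite, by Young's inequality, so it is continuous along segments. The norm $\|T_z\|_{p\to q}$ is lower semicontinuous in $(1/p,1/q)$, as one sees by testing on pairs of simple functions. Hence the estimates extend to $2\le p\le q\le\infty$.

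For $1\le p\le q\le2$ we use duality. Since $\int g_\zeta g_{\zeta'}\dd\xi=g_{\zeta+\zeta'}(0)$, and the norm of a Gaussian is computed by pairing it with Gaussians,
$$
G_{p,q}(z)=\sup_{\zeta,\zeta'}\frac{|g_{\zeta+\zeta'+z}(0)|}{\|g_\zeta\|_p\,\|g_{\zeta'}\|_{q'}}=G_{q',p'}(\bar z).\qedhere
$$
\end{proof}

\subsection{Comparison with Gauss space}
\begin{thm}\label{t:gauss}
Suppose that $L$ satisfies $BE(K,\infty)$, and that $1<p\le q\le2$ or $2\le p\le q<\infty$. If $\Re z>0$, $K|\Im z|\le\pi/2$ and $Kz\in\mathbf E_{p,q}$, then $\|T_z\|_{p\to q}\le1$.
\end{thm}
\begin{proof}
By scaling we may assume that $K=1$. Write $z=x+iy$. Squaring the inequality in \eqref{Epq} and multiplying by $e^{2x}/4$, we obtain
\begin{equation}\label{E2}
\big((p-1)e^x-e^{-x}\big)\big((q-1)e^{-x}-e^x\big)\le(p-2)(q-2)\cos^2y .
\end{equation}
We use only this inequality. It is invariant under $(p,q)\mapsto(q',p')$, so by duality we may assume that $2\le p\le q$.

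If $p=2$ or $|y|=\pi/2$, then \eqref{E2} says that $e^{2x}\ge q-1$. By domination and \eqref{nelson},
\begin{equation}\label{viaL2}
\|T_zf\|_q\le\big\|P_x|T_{iy}f|\big\|_q\le\|f\|_2\le\|f\|_p .
\end{equation}
Otherwise we divide \eqref{E2} by $(p-2)(q-2)$ and get
$$
\Big(\cosh x+\frac{\sinh x}{\kappa_0}\Big)\Big(\cosh x-\frac{\sinh x}{\kappa_1}\Big)\le\cos^2y .
$$
Define $\tau>0$ by $\eta=e^{-\tau}=\cos y\,/(\cosh x+\kappa_0^{-1}\sinh x)$. The last inequality is then equivalent to
$$
\frac{(1+\eta^2)\cosh x-2\eta\cos y}{\sinh x}\le\frac1{\kappa_1}-\frac{\eta^2}{\kappa_0}.
$$
The left hand side equals $(1-\eta^2)/\kappa$, with $\kappa$ as in \eqref{kappa}. Therefore
$$
e^{-2\tau}\Big(\frac\kappa{\kappa_0}-1\Big)\le\frac\kappa{\kappa_1}-1 .
$$
Since $\kappa_0\le\kappa_1$ and $\tau>0$, this forces $\kappa\ge\kappa_1$. By \eqref{nelson} it also gives $\|P_\tau\|_{\kappa/\kappa_1\to\kappa/\kappa_0}\le1$. Now apply Theorem \ref{t:two}(ii) and \eqref{transfer}.
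\end{proof}

The Hodge-Laguerre semigroup has period $2\pi i$, and there $K=1/2$. So the restriction on $\Im z$ disappears.

\begin{cor}
Let $\alpha\in[-1/2,\infty)^d$ and let $p,q$ be as in Theorem \ref{t:gauss}. If $\Re z>0$ and $z/2\in\mathbf E_{p,q}$, then $\|e^{-z\BL_\alpha}\|_{p\to q}\le e^{-r\Re z/2}$ on $r$-forms.
\end{cor}

\begin{remark}\label{r:sharp}
Theorem \ref{t:euclid} is an equality for the heat semigroup of $\BR^N$. It is also an equality for the Neumann heat semigroup of any open convex cone in $\BR^N$, as radial Gaussians show; so it is sharp for every $\vartheta\in(0,1]$. By the theorem of Weissler and Epperson, no other point of the strip can be added in Theorem \ref{t:gauss}. We do not determine the optimal region outside the strip.

Neither theorem extends to all $p<2<q$. For the Dirichlet Laplacian on a Euclidean ball, an eigenfunction shows that $\|T_{1+iy}\|_{p\to q}$ is bounded below, whereas $G_{p,q}(1+iy)\to0$ as $y\to\infty$ by the dispersive estimate. Next let $q=p'>2$ and $e^{2x_0}=q-1$. Then $z_0=x_0+i\pi/2$ lies in $\mathbf E_{p,q}$, and \eqref{E2} reads $|\sinh(x-x_0)|\ge\sinh x_0\,|\cos y|$. So $cz_0\notin\mathbf E_{p,q}$ for $c$ slightly larger than $1$, although $c$ times the Ornstein-Uhlenbeck operator satisfies $BE(1,\infty)$.
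\end{remark}

\section{The weight function}\label{s:weight}
In this section $L$ satisfies \eqref{BE0N} or \eqref{BEK}, and $h=c+h_0\in\sA$, with $c>0$ and $0\le h_0\in D(L)$. For $s,\sigma\ge0$ define
$$
\ell_\sigma=\log P_\sigma h,\qquad W(s,\sigma)=P_s\ell_\sigma .
$$
Both functions belong to $\sA$.

\begin{lem}\label{l:W}
The map $(s,\sigma)\mapsto W(s,\sigma)-\log c$ is of class $C^1$ from $[0,\infty)^2$ to $L^2(\mu)$, and
$$
\partial_sW=LW,\qquad\partial_\sigma W=LW+P_s\Gamma(\ell_\sigma).
$$
The functions $W$, $\partial_sW$ and $\partial_\sigma W$ are uniformly bounded.
\end{lem}
\begin{proof}
We have $c\le P_\sigma h\le\|h\|_\infty$ and, by \eqref{chain},
$$
\partial_\sigma\ell_\sigma=\frac{P_\sigma Lh}{P_\sigma h}=L\ell_\sigma+\Gamma(\ell_\sigma),\qquad\Gamma(\ell_\sigma)=\frac{\Gamma(P_\sigma h)}{(P_\sigma h)^2}.
$$
The function $\Gamma(P_\sigma h)$ is bounded by $\|\Gamma(h)\|_\infty$. It depends continuously on $\sigma$ in $L^1$, hence also in $L^2$. So $\partial_\sigma\ell_\sigma$, $\Gamma(\ell_\sigma)$ and $L\ell_\sigma$ are uniformly bounded and continuous in $L^2$. The lemma follows on applying $P_s$.
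\end{proof}

\begin{prop}\label{p:diff}
Let $z(t)$, $s(t)\ge0$ and $\sigma(t)\ge0$ be $C^1$ functions on an interval $[0,t_*]$, with $z(0)=0$ and $\Re z'>0$. Let $\nu(t)$ be real, $\kappa>0$ and $f\in D(\BL)$. Put
$$
u=T_{z(t)}f,\qquad w=W(s(t),\sigma(t)),\qquad\Phi(t)=\int|u|^2e^{\kappa w}\dd\mu .
$$
Then $\Phi'\le\kappa\int|u|^2e^{\kappa w}\,\Psi\dd\mu$, where
\begin{equation}\label{Psi}
\Psi=(s'+\sigma'+\nu)\,Lw+\sigma'P_s\Gamma(\ell_\sigma)+\frac{\kappa(|z'|^2+\nu^2)}{2\Re z'}\,\Gamma(w).
\end{equation}
\end{prop}
\begin{proof}
The map $t\mapsto|u|^2$ is $C^1$ in $L^1$. By Lemma \ref{l:W}, $t\mapsto e^{\kappa w}$ is Lipschitz in $L^\infty$, with weak$^*$ derivative $\kappa e^{\kappa w}w'$. Hence $\Phi$ is differentiable and
$$
\Phi'=-2\Re\big(z'\langle\BL u,e^{\kappa w}u\rangle\big)+\kappa\int|u|^2e^{\kappa w}\big((s'+\sigma')Lw+\sigma'P_s\Gamma(\ell_\sigma)\big)\dd\mu .
$$
Apply Proposition \ref{p:energy} to $\kappa w$, with $\zeta=z'$.
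\end{proof}

\section{Proof of the Two-Weight Theorem}\label{s:proof}
It suffices to prove \eqref{two} for $f\in D(\BL)$ and $h$ as in Section \ref{s:weight}. Indeed, it then holds for all $f\in L^2$ by density. If $0\le h\in L^2\cap L^\infty$, the functions
$$
h_n=\frac1n+n\int_{1/n}^{2/n}P_th\dd t
$$
are of the required form, by \eqref{revP}. Along a subsequence, $h_n\to h$ and $P_\tau h_n\to P_\tau h$ boundedly and almost everywhere, so \eqref{two} passes to the limit. Monotone convergence then gives the general case.

In each case we choose curves such that $(z(t),s(t),\sigma(t))$ goes from $(0,0,\tau)$ to $(z,0,0)$. Then
$$
\Phi(0)=\int|f|^2(P_\tau h)^\kappa\dd\mu,\qquad\Phi(t_*)=\int|T_zf|^2h^\kappa\dd\mu,
$$
and we must show that $\Phi(t_*)\le C\,\Phi(0)$.

\begin{proof}[Proof of Theorem \ref{t:two}(i)]
We take $t_*=\tau$ and $\sigma(t)=\tau-t$.

If $\kappa^2+\rho^2\le1$, choose $z(t)=tz/\tau$, $s=0$ and $\nu=1$. The assumption says that $\kappa(|z'|^2+1)\le2\Re z'$. Since $w=\ell_\sigma$, we get $\Psi\le0$, as required.

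Suppose next that $\kappa^2+\rho^2>1$ and $\kappa<1$. Let $v_1<v_0$ be the roots of $\kappa+\rho v=\langle v\rangle$, and write $1-\kappa z/\tau=\rho e^{i\gamma}$. Rescaling $L$ and $\BL$, we may assume that $\tau=v_0-v_1$. With $v=v_0-t\in[v_1,v_0]$, define
$$
z'(t)=\frac1\kappa\Big(1-e^{i\gamma}\frac v{\langle v\rangle}\Big),\qquad s(t)=\frac v\kappa\big(\kappa+\rho v-\langle v\rangle\big),\qquad\nu(t)=\frac1{\kappa\langle v\rangle}.
$$
Then $\Re z'>0$, $s\ge0$ and $s(0)=s(\tau)=0$. Moreover $z(\tau)=z$, because $\langle v_0\rangle-\langle v_1\rangle=\rho\tau$. A direct computation gives
$$
\kappa^2(|z'|^2+\nu^2)=2-\frac{2v\cos\gamma}{\langle v\rangle}=2\kappa\Re z',\qquad\frac{\mathrm ds}{\mathrm dv}=\frac{2s}v+\nu-1 .
$$
The second identity means that $s'+\sigma'+\nu=-2s/v$. Hence, by \eqref{Psi} and \eqref{BE0N},
$$
\Psi=-\frac{2s}vLw-P_s\Gamma(\ell_\sigma)+\Gamma(w)\le-\frac{2s}vLw-\frac{2s}N(Lw)^2\le\frac{Ns}{2v^2}.
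$$
By Proposition \ref{p:diff},
$$
\Phi'\le\frac N2\,\frac{\kappa+\rho v-\langle v\rangle}v\,\Phi .
$$
Integration gives $\Phi(\tau)\le e^{N\Lambda(\kappa,\rho)/2}\Phi(0)$.

Finally, if $\kappa=1$, apply what we have proved to the pair $(\tilde\kappa,\tilde\kappa\tau)$, which has the same $\rho$, and let $\tilde\kappa\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}(ii)]
We may assume that $K=1$. Note that $0<\kappa\le1$, because $\cosh(\tau-x)\ge\cos y$. Take $t_*=x$, put $\eta=e^{-\tau}$, and define
$$
B(t)=\frac{\eta\sinh(x-t)+e^{iy}\sinh t}{\sinh x},\qquad R=|B|^2,\qquad S=\eta^2+\frac\kappa2\big(R'-R'(0)\big).
$$
The function $B$ does not vanish on $[0,x]$, since $|y|<\pi$, and its argument goes from $0$ to $y$. As $B''=B$, we have $R''=2|B'|^2+2|B|^2>0$. So $S$ is increasing. By \eqref{kappa},
$$
\frac{R'(x)-R'(0)}2=\frac{(1+\eta^2)\cosh x-2\eta\cos y}{\sinh x}=\frac{1-\eta^2}\kappa .
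$$
Hence $S(0)=R(0)=\eta^2$ and $S(x)=R(x)=1$. Writing $B=B_+e^t+B_-e^{-t}$, we find
$$
S-R=-(1-\kappa)|B_+|^2e^{2t}-(1+\kappa)|B_-|^2e^{-2t}+\text{const}.
$$
This function is concave and vanishes at both endpoints. Therefore $S\ge R$ on $[0,x]$.

We may thus choose
$$
z(t)=t+i\arg B(t),\qquad s=\frac12\log\frac SR,\qquad\sigma=-\frac12\log S,\qquad\nu=\frac{R'}{2R}.
$$
These curves have the required endpoints, and $s,\sigma\ge0$. Moreover
$$
s'+\sigma'+\nu=0,\qquad|z'|^2+\nu^2=1+\Big|\frac{B'}B\Big|^2=\frac{R''}{2R},\qquad\sigma'e^{2s}=-\frac{\kappa R''}{4R}.
$$
By \eqref{Psi} and \eqref{BEK},
$$
\Psi=\frac{\kappa R''}{4R}\Big(\Gamma(P_s\ell_\sigma)-e^{-2s}P_s\Gamma(\ell_\sigma)\Big)\le0 .
$$
So $\Phi$ is nonincreasing.
\end{proof}

\section{Spectral multipliers}\label{s:mult}
Fix $p\in(1,\infty)$, $p\ne2$, and write $\phi=\phi_p$. A symmetric contraction semigroup is a self-adjoint semigroup $e^{-tA}$ on a scalar $L^2$ space which is contractive on every $L^q$, $1\le q\le\infty$. We need the following special case of \cite[Theorem 1]{CD1}.

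\begin{thm}[Carbonaro and Dragi\v{c}evi\'c]\label{t:CD}
If $e^{-tA}$ is a symmetric contraction semigroup and $m$ is holomorphic near $\overline{S_\phi}$, then
$$
\|m(A)\|_{p\to p}\le C(p)\max_{0\le j\le2}\ \sup_{\lambda\in S_\phi}|\lambda^jm^{(j)}(\lambda)| .
$$
\end{thm}

Gaussian second quantisation transfers such estimates to $\BL$, with no dependence on the dimension of $\sH$.

\begin{lem}\label{l:vector}
Let $m$ be bounded and continuous on $[0,\infty)$. If $\|m(A)\|_{p\to p}\le M$ for every symmetric contraction semigroup $e^{-tA}$, then $\|m(\BL)\|_{p\to p}\le M$.
\end{lem}
\begin{proof}
Let $E_1,\dots,E_n\subseteq Y$ be disjoint sets of finite positive measure. Let $\Pi$ be the orthogonal projection onto the functions $\sum f_j\mathbf 1_{E_j}$, $f_j\in\sH$, and put $U=\Pi T_\varepsilon\Pi$. As the family of sets is refined and enlarged, $m((I-U)/\varepsilon)$ tends strongly in $L^2$ to $m((I-T_\varepsilon)/\varepsilon)$. The latter tends strongly to $m(\BL)$ as $\varepsilon\to0$. By Fatou's lemma it suffices to estimate $m((I-U)/\varepsilon)$ on the range of $\Pi$.

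By domination and self-adjointness, $(Uf)_j=\sum_kp_{jk}C_{jk}f_k$, where
$$
p_{jk}=\mu(E_j)^{-1}\langle P_\varepsilon\mathbf 1_{E_k},\mathbf 1_{E_j}\rangle
$$
and the $C_{jk}$ are contractions of $\sH$ with $C_{kj}=C_{jk}^*$. Let $\gamma$ be the standard Gauss measure on $\sH$. For a contraction $C$ consider the Mehler operator
$$
\mathcal M_CF(\xi)=\int F\big(C^*\xi+(I-C^*C)^{1/2}\xi'\big)\dd\gamma(\xi').
$$
It is a Markov operator on $L^2(\gamma)$ with adjoint $\mathcal M_{C^*}$, and it maps $\langle v,\cdot\rangle$ to $\langle Cv,\cdot\rangle$. So the matrix $\tilde U=(p_{jk}\mathcal M_{C_{jk}})$ is a symmetric sub-Markov operator on $\{1,\dots,n\}\times\sH$, where the point $j$ has mass $\mu(E_j)$. Hence the hypothesis applies to $A=(I-\tilde U)/\varepsilon$.

The map $Jf(j,\xi)=\langle f_j,\xi\rangle$ satisfies $\tilde UJ=JU$, and it is a constant multiple of an isometry for the $L^p$ norms. Therefore $m((I-U)/\varepsilon)$ has norm at most $M$ on the range of $\Pi$.
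\end{proof}

For $b\ge0$ define the closed region
$$
\Omega_b=\big\{\xi+i\eta:\ \xi\ge-1,\ \ |\eta|\le\max\big(1,\ \xi\tan\phi-b|\xi|^{1/3}\big)\big\}.
$$
If $b>0$, it contains no translate of $S_\phi$, and $\Omega_b\setminus(S_\phi+a)$ is bounded for every $a>0$.

\begin{lem}\label{l:res}
If $L$ satisfies $BE(K,\infty)$, then
$$
\|(\BL-\lambda)^{-1}\|_{p\to p}\le C(p,b,K)\,|\lambda|^{-1/3}\qquad\forall\lambda\in\partial\Omega_b .
$$
\end{lem}
\begin{proof}
By duality we may assume that $p>2$. We treat $\lambda=\xi+i\eta$ with $\eta\ge0$; for $\eta<0$ one uses the conjugate path. For $x>0$, the point $x+iy$ lies in $\mathbf E_{p,p}$ exactly when $\tan\phi\,|\sin y|\le\sinh x$. Let $\mathcal C$ be the path
$$
z=(x+iy)/K,\qquad\sinh x=\tan\phi\,\sin y,\qquad0\le y\le\pi/2,
$$
and let $z_*$ be its endpoint. By the spectral theorem,
$$
(\BL-\lambda)^{-1}=\int_{\mathcal C}e^{\lambda z}T_z\dd z+e^{\lambda z_*}T_{z_*}(\BL-\lambda)^{-1}.
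$$
On $\mathcal C$ we have $\|T_z\|_{p\to p}\le1$, by Theorem \ref{t:gauss}. Also $\|T_{z_*}\|_{2\to p}\le1$ by \eqref{viaL2}, and $\|(\BL-\lambda)^{-1}\|_{p\to2}\le1$ because $\lambda$ has distance at least $1$ from $[0,\infty)$.

If $\xi\le0$, then $|\lambda|\le\sqrt2$ and $\Re(\lambda z)\le0$ on $\mathcal C$. If $\xi>0$, we use the inequalities $x\le\tan\phi\,(y-y^3/7)$ and $\eta\ge\xi\tan\phi-b\xi^{1/3}$ to get
$$
K\Re(\lambda z)=\xi x-\eta y\le b\,\xi^{1/3}y-\frac{\tan\phi}7\,(\xi^{1/3}y)^3 .
$$
Since $|\mathrm dz|\le K^{-1}(1+\tan\phi)\dd y$, both terms above are $O((1+|\xi|)^{-1/3})$.
\end{proof}

\begin{thm}\label{t:mult}
Suppose that $L$ satisfies $BE(K,\infty)$ and that $b\ge0$. Let $m$ be holomorphic near $\Omega_b$, with
$$
M=\max_{0\le j\le3}\ \sup_{\lambda\in\Omega_b}(1+|\lambda|)^j|m^{(j)}(\lambda)|<\infty .
$$
Then $\|m(\BL)\|_{p\to p}\le C(p,b,K)\,M$. In particular, on $r$-forms,
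$$
\|m(\BL_\alpha-r/2)\|_{p\to p}\le C(p,b)\,M
$$
for all $d$, all $r$ and all $\alpha\in[-1/2,\infty)^d$.
\end{thm}
\begin{proof}
We split $m$ into a multiplier on the whole sector and a decaying remainder. Put $a=2+\cot\phi$ and $\psi(\lambda)=D(\lambda+a)^{1/3}$, where $D\ge1$. On $\Omega_0$, which contains both $\Omega_b$ and $\overline{S_\phi}$, we have $|\lambda+a|\ge1$ and $|\arg\psi|\le\phi/3$. So, for $\lambda\in\Omega_0$, the point $\tilde\lambda=\lambda+\psi(\lambda)$ satisfies
$$
\tan\phi\,\Re\tilde\lambda-|\Im\tilde\lambda|\ge cD|\lambda+a|^{1/3}-C,\qquad|\tilde\lambda|^{1/3}\le CD^{1/3}|\lambda+a|^{1/3},
$$
with $c,C>0$ depending only on $p$. We can therefore fix $D=D(p,b)$ so large that, for all $\lambda\in\Omega_0$, we have $\tilde\lambda\in\Omega_b$ and $\Re\tilde\lambda\ge\Re\lambda+2$. Then $|\tilde\lambda|$ is comparable to $1+|\lambda|$. From now on the constants may depend on $p$, $b$ and $K$.

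Define
$$
m_0(\lambda)=m(\tilde\lambda)-\psi(\lambda)\,m'(\tilde\lambda).
$$
This function is holomorphic near $\Omega_0$. By the chain rule, $|\lambda^jm_0^{(j)}(\lambda)|\le CM$ on $\Omega_0$ for $j\le2$. Theorem \ref{t:CD} and Lemma \ref{l:vector} give $\|m_0(\BL)\|_{p\to p}\le CM$.

The vertical sections of $\Omega_b$ are intervals which increase with $\xi$. So each $\lambda\in\Omega_b$ is joined to $\tilde\lambda$ inside $\Omega_b$ by a horizontal segment followed by a vertical one. This path has length at most $2|\psi(\lambda)|$, and its points have real part at least $\Re\lambda$. Taylor's formula at $\tilde\lambda$ shows that $m_1=m-m_0$ satisfies
$$
|m_1(\lambda)|\le CM\,|\psi(\lambda)|^2(1+|\lambda|)^{-2}\le CM(1+|\lambda|)^{-4/3}\qquad\forall\lambda\in\Omega_b .
$$
By Cauchy's formula and the spectral theorem,
$$
m_1(\BL)=\frac1{2\pi i}\int_{\partial\Omega_b}m_1(\lambda)\,(\lambda-\BL)^{-1}\dd\lambda .
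$$
Lemma \ref{l:res} now gives $\|m_1(\BL)\|_{p\to p}\le CM$.
\end{proof}

\begin{remark}
For the Ornstein-Uhlenbeck operator $A$, the multiplier theorem on $S_\phi$ goes back to \cite{GMMST}. By \cite{HMM}, holomorphy in $S_\phi$ is necessary for the operators $m(tA)$, $t>0$, to be uniformly bounded on $L^p$. This does not conflict with Theorem \ref{t:mult}, whose hypothesis is not invariant under dilations.
\end{remark}

\end{document}
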